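# Knot distortion and the zeros of the Alexander polynomial

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Alexander polynomial of a knot of distortion $D$ has no zero within distance $c/D^2$ of $1$. We also prove the converse: up to the value of the constant, this is the only restriction that distortion places on the Alexander polynomial. It follows that the torus knot $T_{p,q}$ has distortion at least $c\sqrt{pq}$. In particular the distortion of $T_{2,q}$ tends to infinity, which answers a question of Pardon and of Gromov and Guth.

## 1. Introduction

A *knot* is a tame rectifiable simple closed curve $\gamma\subset\mathbb R^3$. Its *distortion* and its *conformal length* are
$$\delta(\gamma)=\sup_{x\ne y\in\gamma}\frac{d_\gamma(x,y)}{|x-y|},\qquad \Lambda(\gamma)=\sup_{a\in\mathbb R^3,\ r>0}\frac{\ell(\gamma\cap B(a,r))}{r},$$
where $\ell$ is length and $d_\gamma$ is distance along $\gamma$. One has $1\le\Lambda\le4\delta$ [GG, Lemma 4.1]. The distortion $\delta(K)$ of a knot type is the infimum over its representatives. The symbols $\lesssim$, $\gtrsim$, $\asymp$ and the letters $c,C$ refer to universal constants.

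### Previous results

Gromov [G] asked whether $\delta(K)$ is bounded. The following lower bounds show that it is not.

- Pardon [P] bounded $\delta$ below by representativity. In particular $\delta(T_{p,q})\ge\min(p,q)/160$.
- Gromov and Guth [GG] bounded it below by the volume times the Cheeger constant of a hyperbolic 3-fold branched cover.
- Blair, Campisi, Taylor and Tomova [BCTT] bounded it below by the minimum of bridge number and bridge distance.
- Vasudevan [Vas] proved $\delta(T_{p,p+1}\#K)\gtrsim p$ for every $K$.

All these proofs use distortion only through $\Lambda$. A closed $n$-braid can be drawn with $\Lambda\lesssim n$ [GG, §4], so they say nothing about $T_{2,q}$. Whether $\delta(T_{2,q})\to\infty$ was raised in [P] and [GG], and is listed as open in [Vas]. To my knowledge the best bounds were
$$5\pi/3\le\delta(T_{2,q})\lesssim q/\log q,$$
due to Denne and Sullivan [DS] and to Studer [S]. Gromov and Guth also pointed out a general obstacle: the standard knot invariants all appear to be unbounded on knots of distortion below $100$.

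### New results

The Alexander polynomials of knots are the $\Delta\in\mathbb Z[t^{\pm1}]$ with $\Delta(t^{-1})=\Delta(t)$ and $\Delta(1)=1$. Put
$$\rho(\Delta)=\min\big(\{1\}\cup\{|t-1| : t\in\mathbb C^*,\ \Delta(t)=0\}\big).$$

**Theorem A.** *Every knot $\gamma$ satisfies $\Lambda(\gamma)\,\delta(\gamma)\gtrsim1/\rho(\Delta_\gamma)$. Hence $\delta(\gamma)\gtrsim\rho(\Delta_\gamma)^{-1/2}$.*

**Theorem B.** *Every Alexander polynomial $\Delta$ is that of a smooth knot $\gamma$ with $\delta(\gamma)\lesssim\rho(\Delta)^{-1/2}$.*

Together these determine the least distortion compatible with a given Alexander polynomial:
$$\inf\{\delta(K):\Delta_K=\Delta\}\ \asymp\ \rho(\Delta)^{-1/2}.$$
The constants do not depend on the degree or the coefficients of $\Delta$.

**Corollary 1.** *Let $p,q\ge2$ be coprime. Then $\delta(T_{p,q})\gtrsim\sqrt{pq}$. The same bound holds for every connected sum $T_{p,q}\#K$, every $(p,q)$-cable, and every knot concordant to $T_{p,q}$.*

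So only finitely many torus knots have distortion below a given bound. Up to constants, Corollary 1 contains Pardon's torus knot bound and Vasudevan's theorem.

**Corollary 2.** *Let $K_n$ be obtained from $K$ by $n$ full twists along an unknotted circle whose linking number with $K$ is $k\ge2$. Then $\delta(K_n)\gtrsim k\sqrt{|n|}$ for all large $|n|$.*

**Corollary 3.** *If $K$ has genus $g$ and Conway polynomial $\sum a_{2j}z^{2j}$, then*
$$|a_{2j}|\le\binom gj\,(C\delta(K))^{4j},\qquad \det K\le(C\delta(K))^{4g}.$$
*In particular, twist knots have unbounded distortion, and only finitely many alternating knots have both genus and distortion below a given bound.*

**Corollary 4.** *An L-space knot of genus $g\ge2$, for instance a knot with a lens space surgery, has distortion $\gtrsim\sqrt{g/\log g}$.*

We do not determine the exact growth of $\delta(T_{2,q})$, which now lies between $\sqrt q$ and $q/\log q$. By Theorem B, the Alexander polynomial alone cannot improve the lower bound. For representatives of bounded conformal length, Theorem A gives the linear growth suggested in [GG].

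### Method

A zero $t=e^w$ of $\Delta_\gamma$ gives a nonzero class in the twisted cohomology of the complement, as in the work of de Rham [dR]. We represent it by a vector field $\alpha$ that vanishes near $\gamma$ and satisfies $\operatorname{curl}\alpha=-wH\times\alpha$, where $H$ is the magnetic field of $\gamma$.

An $L^1$ inequality for magnetic fields (§2) shows that $\alpha$ has small circulation around closed loops. The distortion bound extends this to paths with both ends on $\gamma$. If $|w|\Lambda\delta$ is small, we can then halve $\|\alpha\|_\infty$ without changing the class, which leads to a contradiction (§3). The corollaries are proved in §4, and Theorem B in §§5–6.

## 2. An inequality for magnetic fields

A *chain* $P$ is a finite sum of oriented rectifiable paths. We define $\ell(P)$ and $\Lambda(P)$ by counting length with multiplicity. The Biot–Savart field of $P$ is
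$$H_P(x)=\frac1{4\pi}\int_P\frac{dy\times(x-y)}{|x-y|^3}.$$

**Proposition 2.1.** *For every knot $\gamma$ and every closed rectifiable path $\Gamma$,*
$$\int_{\mathbb R^3}|H_\Gamma\times H_\gamma|\lesssim\Lambda(\gamma)\,\ell(\Gamma).$$

The cross product matters here, since $\int|H_\gamma|^2$ diverges even for a round circle. We begin with estimates that do not use it. For any chain $P$,
$$|H_P(x)|\lesssim\frac{\Lambda(P)}{d(x,P)},\qquad \int_{B(a,r)}|H_P|\lesssim\Lambda(P)\,r^2. \tag{2.1}$$
The first follows by summing over dyadic shells about $x$. For the second, apply the first to the part of $P$ outside $B(a,2r)$, and Fubini's theorem to the part inside.

Let $\sigma$ be a closed path in $B(a,r)$. Subtracting the value of the kernel at $y=a$ gives $|H_\sigma(x)|\lesssim\ell(\sigma)\,r\,|x-a|^{-3}$ for $|x-a|\ge2r$. Summing over dyadic shells and using (2.1), we get
$$\int_{|x-a|\ge2r}|H_P|\,|H_\sigma|\lesssim\Lambda(P)\,\ell(\sigma). \tag{2.2}$$

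Finally, for any chain $Q$ in $B(a,r)$,
$$\int_{B(a,2r)}|H_P|\,|H_Q|\lesssim\Lambda(P)\int_Q\log\Big(2+\frac r{d(y,P)}\Big)\,ds(y). \tag{2.3}$$
By Fubini it suffices to bound $\int_{B(y,3r)}|H_P(x)|\,|x-y|^{-2}dx$ for $y\in Q$. By (2.1), the ball of radius $d(y,P)/2$ about $y$ contributes $\lesssim\Lambda(P)$, and so does each dyadic shell outside it. This proves (2.3).

Call an embedded polygonal arc $J$ *taut* if the subarc between any two of its points $x,y$ has length at most $7|x-y|$. Then $\Lambda(J)\lesssim1$.

**Lemma 2.2.** *If $J$ is taut and $P$ is a closed rectifiable path, then $\int_{\mathbb R^3}|H_J\times H_P|\lesssim\ell(P)$.*

*Proof.* Almost every translate of $P$ misses $J$. By Fatou's lemma we may therefore assume that $P$ misses $J$. Write $d(y)=d(y,J)$. If $d(p)\ge2\ell(P)$ for some $p\in P$, the claim follows from (2.2) and (2.3) with $a=p$ and $r=\ell(P)$. So assume $d<2\ell(P)$ on $P$.

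Start at any $p_0\in P$. Cut $P$ into consecutive paths $P_i$ from $p_i$ to $p_{i+1}$ of length $r_i=d(p_i)/2$, allowing the last one to be shorter so that it ends at $p_N=p_0$. Then $\sum r_i\le2\ell(P)$.

Let $q_i$ be a point of $J$ nearest to $p_i$, with $q_N=q_0$. Let $S_i$ be the segment from $q_i$ to $p_i$, and let $J_i$ be the subarc of $J$ running from $q_i$ to $q_{i+1}$. The closed path
$$\sigma_i=S_i+P_i-S_{i+1}-J_i$$
has length at most $(2+1+3+42)r_i<50r_i$. Since $J$ is an arc, $\sum H_{J_i}=0$. Hence $H_P=\sum H_{\sigma_i}$, and it suffices to show that $\int|H_J\times H_{\sigma_i}|\lesssim r_i$.

Outside $B(p_i,100r_i)$ this follows from (2.2). Inside, apply (2.3) to the four pieces separately.

- On $P_i$ we have $d\ge r_i$.
- On $S_i$ and $S_{i+1}$, $d$ equals the distance to the endpoint on $J$.
- For $J_i$, use $H_J\times H_{J_i}=H_{J\setminus J_i}\times H_{J_i}$. A point of $J_i$ at arclength $s$ from the nearer end of $J_i$ has distance at least $s/7$ from $J\setminus J_i$.

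Each piece therefore contributes $\lesssim\int_0^{50r_i}\log(2+350r_i/s)\,ds\lesssim r_i$. ∎

**Lemma 2.3.** *If $J$ is taut and $\gamma$ is a knot, then for all $a$ and $r$,*
$$\int_{B(a,2r)}|H_J\times H_\gamma|\lesssim\Lambda(\gamma)\,r.$$

*Proof.* Write $\Lambda=\Lambda(\gamma)$. By the coarea inequality, some sphere $\partial B(a,s)$ with $3r\le s\le4r$ meets $\gamma$ in at most $4\Lambda$ points. Replace each arc of $\gamma$ outside this sphere by a great-circle arc with the same endpoints. This gives a closed path $P$ with $\ell(P)\lesssim\Lambda r$. (If $\gamma$ lies entirely outside, take $P$ empty.)

The chain $\gamma-P$ consists of part of $\gamma$ and at most $4\Lambda$ circular arcs, so $\Lambda(\gamma-P)\lesssim\Lambda$. It has distance at least $r$ from $B(a,2r)$. By (2.1),
$$\int_{B(a,2r)}|H_J|\,|H_\gamma-H_P|\lesssim r^2\cdot\Lambda/r.$$
Now apply Lemma 2.2 to $P$. ∎

The next lemma is a lattice version of the surgery lemma of Hernandez and Spector [HS].

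**Lemma 2.4.** *A closed edge path $\Gamma$ in the lattice $\varepsilon\mathbb Z^3$ is a sum of closed paths $\sigma_i$, each made of at most three taut arcs, with $\sum\ell(\sigma_i)\le3\ell(\Gamma)$.*

*Proof.* Consider the nonconstant edge subpaths of $\Gamma$ whose length is at least twice the $\ell^1$-distance between their endpoints. The path $\Gamma$ is one of them. Let $J$ be a shortest one, and let $J'$ be $J$ without its last edge.

Every nonconstant edge subpath of $J'$ has length less than twice the $\ell^1$-distance between its ends. In particular $J'$ is embedded. If $x,y\in J'$ lie on equal or consecutive edges, the subarc between them has length $|x-y|_1$. Otherwise $|x-y|\ge\varepsilon$, and passing to the nearest vertices bounds that length by $2|x-y|_1+3\varepsilon\le7|x-y|$. So $J'$ is taut.

Let $S$ be a shortest edge path with the same endpoints as $J$. It is taut too, so $\sigma=J-S$ is made of at most three taut arcs. Replacing $J$ by $S$ shortens $\Gamma$ by at least $\ell(J)/2\ge\ell(\sigma)/3$. Induct on the number of edges. ∎

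*Proof of Proposition 2.1.* If $\Gamma$ is made of at most three taut arcs, take $a\in\Gamma$ and $r=\ell(\Gamma)$, and combine Lemma 2.3 with (2.2). Lemma 2.4 then gives the result for lattice paths.

A general $\Gamma$ is a uniform limit of closed lattice paths $\Gamma_n$ with $\ell(\Gamma_n)\le2\ell(\Gamma)$. Then $H_{\Gamma_n}\to H_\Gamma$ pointwise off $\Gamma$, and Fatou's lemma applies. ∎

## 3. Proof of Theorem A

Fix a knot $\gamma$. Write $\Omega=\mathbb R^3\setminus\gamma$, $H=H_\gamma$, $\Lambda=\Lambda(\gamma)$, $\delta=\delta(\gamma)$ and $d(x)=d(x,\gamma)$. We identify vector fields with 1-forms.

On $\Omega$ the form $H$ is closed, and its periods are the linking numbers with $\gamma$. So on the infinite cyclic cover $\tilde\Omega$ there is a function $\omega$ with $d\omega=H$ and $\omega\circ\tau=\omega+1$, where $\tau$ generates the deck group. Up to a unit, $\Delta_\gamma$ is the characteristic polynomial of $\tau$ on the finite-dimensional space $H_1(\tilde\Omega;\mathbb C)$ [R].

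Let $t=e^w$ be a zero of $\Delta_\gamma$, so that $t\ne1$. Call a smooth complex vector field $\alpha$ on $\mathbb R^3$ *admissible* if it vanishes near $\gamma$, it is bounded together with its first derivatives, and
$$\operatorname{curl}\alpha=-w\,H\times\alpha.$$
This equation says exactly that $e^{w\omega}\alpha$ is a closed 1-form on $\tilde\Omega$.

**Lemma 3.1.** *There is an admissible $\alpha$ such that $e^{w\omega}\alpha$ is not exact.*

*Proof.* Since $t$ is an eigenvalue of $\tau^*$ on $H^1(\tilde\Omega;\mathbb C)$, there is a closed, non-exact form $\beta$ with $\tau^*\beta-t\beta=df$. Write $f=f_++f_-$, with $f_+$ supported in $\{\omega\ge0\}$ and $f_-$ in $\{\omega\le1\}$. The locally finite sum
$$g=\sum_{k\ge1}t^{k-1}f_+\circ\tau^{-k}-\sum_{k\ge0}t^{-k-1}f_-\circ\tau^k$$
satisfies $g\circ\tau-tg=f$. After subtracting $dg$ we may assume $\tau^*\beta=t\beta$.

By tameness, $\gamma$ has a bounded open tubular neighbourhood $N$. The preimage of $N\setminus\gamma$ is connected, and $\tau$ acts trivially on its first cohomology. As $t\neq1$, we have $\beta=dh$ there. The function $h\circ\tau-th$ is constant, and we can make it zero by adding a constant to $h$.

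Let $N'$ be the exterior of a large ball containing $N$. It is simply connected, so its preimage is a union of copies permuted freely by $\tau$. There too we can write $\beta=dh$ with $h\circ\tau=th$.

Let $\chi$ be a smooth function supported in $N\cup N'$ and equal to $1$ near $\gamma$ and near infinity. Then $\alpha=e^{-w\omega}(\beta-d(\chi h))$ is $\tau$-invariant. It descends to a compactly supported form on $\Omega$ with the required properties. ∎

**Lemma 3.2.** *There is a universal $c>0$ such that the following holds when $|w|\Lambda\delta\le c$. For every admissible $\alpha$ there is an admissible $\alpha'$ such that $e^{w\omega}(\alpha-\alpha')$ is exact and $\|\alpha'\|_\infty\le\frac12\|\alpha\|_\infty$.*

*Proof.* Let $M=\|\alpha\|_\infty$, which we may assume positive.

*Step 1: closed paths.* For a closed rectifiable path $\Gamma$, Ampère's law $\operatorname{curl}H_\Gamma=\Gamma$ holds in the sense of distributions. Hence
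$$\int_\Gamma\alpha=\int_{\mathbb R^3}H_\Gamma\cdot\operatorname{curl}\alpha=-w\int_{\mathbb R^3}(H_\Gamma\times H)\cdot\alpha.$$
There is no contribution from infinity, because $\alpha$ is bounded and $H_\Gamma=O(|x|^{-3})$. Proposition 2.1 gives $|\int_\Gamma\alpha|\lesssim|w|\Lambda M\,\ell(\Gamma)$.

*Step 2: paths with ends on the knot.* A path $P$ with both ends on $\gamma$ can be closed up by an arc of $\gamma$ of length at most $\delta\,\ell(P)$. Since $\alpha$ vanishes on that arc,
$$\Big|\int_P\alpha\Big|\le\eta\,\ell(P),\qquad\text{where }\eta=C|w|\Lambda\delta M. \tag{3.1}$$
We take $c$ small enough that $\eta\le M$.

*Step 3: an approximate primitive.* Let $a$ be the real or the imaginary part of $\alpha$. As in McShane's extension formula, put
$$u_0(x)=\sup_P\Big(\int_Pa-\eta\,\ell(P)\Big),$$
where $P$ ranges over rectifiable paths from $\gamma$ to $x$. Extending $P$ by a shortest segment back to $\gamma$ and using (3.1) gives $u_0\le2Md$. Taking $P$ to be a shortest segment gives $u_0\ge-2Md$. Appending the segment $[x,y]$ or $[y,x]$ to paths gives
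$$\Big|u_0(y)-u_0(x)-\int_{[x,y]}a\Big|\le\eta|x-y|.$$
So $u_0$ is Lipschitz, vanishes on $\gamma$, and satisfies $|\nabla u_0-a|\le\eta$ almost everywhere.

Choose $\varepsilon>0$ such that $\alpha=0$ on $\{d\le2\varepsilon\}$. On that set $|u_0|\le\eta d$. Let $\chi=\min(1,\max(0,d/\varepsilon-1))$. Then $|\nabla(\chi u_0)-a|\le3\eta$ almost everywhere.

Mollify $\chi u_0$ at a sufficiently small scale, less than $\varepsilon/2$, and combine the real and imaginary parts. Since $\alpha$ is Lipschitz, we obtain a smooth function $u$ that vanishes near $\gamma$, has bounded first and second derivatives, and satisfies
$$|\nabla u-\alpha|\le8\eta,\qquad|u|\le8Md.$$

*Step 4: the new field.* Put $\alpha'=\alpha-\nabla u-wuH$. Then $e^{w\omega}(\alpha-\alpha')$ is the differential of $e^{w\omega}u$. We have $|H|\lesssim\Lambda/d$ by (2.1), and in the same way $|\nabla H|\lesssim\Lambda/d^2$. Hence $\alpha'$ is admissible and
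$$\|\alpha'\|_\infty\lesssim\eta+|w|\Lambda M\lesssim|w|\Lambda\delta M.$$
For small $c$ this gives $\|\alpha'\|_\infty\le M/2$. ∎

*Proof of Theorem A.* Suppose $|w|\Lambda\delta\le c$. Take $\alpha$ from Lemma 3.1, and a loop in $\tilde\Omega$ over which $e^{w\omega}\alpha$ has nonzero integral. Iterating Lemma 3.2 preserves this integral while the fields tend uniformly to zero. This is impossible, so $|w|\Lambda\delta>c$.

If $|t-1|\le\frac12$, we may choose $w$ with $|w|\le2|t-1|$. Thus $\rho(\Delta_\gamma)\ge\min(\frac12,\frac c{2\Lambda\delta})$. Since $1\le\Lambda\delta\le4\delta^2$, the theorem follows. ∎

## 4. Proofs of the corollaries

A bar denotes the substitution $t\mapsto t^{-1}$. Put
$$Y=t-1,\qquad X=t-2+t^{-1}=Y+\bar Y=-Y\bar Y=\frac{Y^2}{1+Y}.$$
Since $|X|\ge|Y|^2/(1+|Y|)$, and likewise for $\bar Y$,
$$0<s\le1\ \text{ and }\ |X|<s^2/2\quad\Longrightarrow\quad|Y|,|\bar Y|<s. \tag{4.1}$$
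The symmetric integer Laurent polynomials form the ring $\mathbb Z[X]$. So $\Delta=F(X)$ with $F(0)=1$, and $F(z^2)$ is the Conway polynomial. By (4.1), $F$ has no zero in $|X|<\rho(\Delta)^2/2$.

*Proof of Corollary 1.* The number $\zeta=e^{2\pi i/pq}$ is a simple zero of
$$\Delta_{T_{p,q}}\doteq\frac{(t^{pq}-1)(t-1)}{(t^p-1)(t^q-1)},$$
where $\doteq$ denotes equality up to a unit. This polynomial divides the Alexander polynomials of $T_{p,q}\#K$ and of every $(p,q)$-cable.

If $K$ is concordant to $T_{p,q}$, then $\Delta_K\Delta_{T_{p,q}}\doteq f\bar f$ for some $f\in\mathbb Z[t]$ [FM]. The right side vanishes to even order at $\zeta$, so $\Delta_K(\zeta)=0$. In all cases $\rho\le2\pi/pq$. ∎

*Proof of Corollary 2.* Let $L$ be the link formed by $K$ and the circle. The Torres formulas give [BM, §2]
$$\Delta_{K_n}(t)\doteq\frac{t-1}{t^k-1}\,\Delta_L(t,t^{-nk}),\qquad\Delta_L(1,s)\doteq\frac{s^k-1}{s-1}.$$
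As $|n|\to\infty$, the entire functions $\Delta_L(e^{-v/nk},e^v)$ of $v$ converge locally uniformly to $\Delta_L(1,e^v)$. By Hurwitz's theorem they have zeros $v_n\to2\pi i/k$. Hence $\rho(\Delta_{K_n})\lesssim1/(|n|k^2)$ for large $|n|$. ∎

*Proof of Corollary 3.* We have $F=\prod_j(1-X/X_j)$ with at most $g$ factors, and $1/|X_j|\le2\rho^{-2}\lesssim\delta(K)^4$. This bounds the coefficients of $F$, and also $\det K=|F(-4)|$. Twist knots have genus one and unbounded determinant. The crossing number of an alternating knot is at most its determinant [Cr]. ∎

*Proof of Corollary 4.* By [OS], the nonzero coefficients of $\Delta$ are alternately $+1$ and $-1$, and the leading term is $t^g$. Put $\varepsilon=\rho/2$. On $|w|\le\varepsilon$ the function $\Phi(w)=\log\Delta(e^w)$ is holomorphic and even, vanishes at $0$, and has real part at most $A=g\varepsilon+\log(2g+1)$.

By the Borel–Carathéodory inequality, its $j$-th Taylor coefficient has modulus at most $2A\varepsilon^{-j}$. Only even $j\ge2$ occur, so $|\Phi(\varepsilon/4)|\le2A/15$. On the other hand, the alternating signs give
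$$\Delta(e^{\varepsilon/4})\ge e^{g\varepsilon/4}(1-e^{-\varepsilon/4})\ge e^{g\varepsilon/4}\,\varepsilon/8.$$
Since $\frac14>\frac2{15}$, we get $g\varepsilon\lesssim\log(g/\varepsilon)$. Hence $\rho\lesssim(\log g)/g$. ∎

## 5. Realizing tree-like Seifert matrices

For an $n\times n$ identity block $I$, put $V_0=\begin{pmatrix}0&I\\0&0\end{pmatrix}$. Let $V=V_0+\Sigma$, where $\Sigma$ is a symmetric integer matrix. Then $V$ is a Seifert matrix, with Alexander polynomial $\Delta_V=t^{-n}\det(tV-V^T)$.

Call $V$ *tree-like* if the index pairs $\{i,n+i\}$ can be assigned to the vertices of a finite rooted tree so that:

- each vertex has at most ten children and receives at most five pairs;
- $\Sigma_{ij}=0$ unless $i$ and $j$ are assigned to equal or adjacent vertices.

**Proposition 5.1.** *Let $V$ be tree-like, with $|\Sigma_{ij}|\le m^2$ for an integer $m\ge1$. Then some smooth knot with Alexander polynomial $\Delta_V$ has distortion $\lesssim m$.*

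We use Seifert's disc with bands, placed at many scales as in the examples of [GG, §4]. The following lemma shows that modifications in disjoint balls do not accumulate distortion. We write $\frac12B$ for the concentric ball of half the radius.

**Lemma 5.2.** *Let $\gamma$ be a knot and let $B_i$ be finitely many disjoint balls. Let $g:\gamma\to\mathbb R^3$ be the identity outside $\bigcup\frac12B_i$ and map $\gamma\cap\frac12B_i$ into $\frac12B_i$. Suppose that $g$ multiplies lengths of arcs by at most $L$, and that $|x-y|\le L'|gx-gy|$ whenever $x,y$ lie in the same $B_i$. Then $\delta(g\gamma)\le L\max(L',5)\,\delta(\gamma)$.*

*Proof.* Suppose $x,y$ do not lie in a common ball. If $x\in\frac12B_i$, then $gy\notin B_i$, so $|x-gx|\le2|gx-gy|$. If $x$ lies in no $\frac12B_i$, then $gx=x$. The same holds for $y$. Thus $|x-y|\le5|gx-gy|$, and the claim follows. ∎

*Proof of Proposition 5.1.* Adding pairs on which $\Sigma$ vanishes does not change $\Delta_V$. So assume that every vertex receives exactly five pairs. Label the vertices by words in $1,\dots,10$, with the empty word at the root.

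*Step 1: a surface with Seifert matrix $V_0$.* Fix a smooth planar disc whose boundary contains a straight segment. Fix a closed ball $U$, centred on the segment, that meets the disc in a half-disc. Choose contracting homotheties $s_1,\dots,s_{10}$ and a ball $B$, all centred on the segment, so that $B,s_1U,\dots,s_{10}U$ are disjoint and lie in the interior of $U$. For a word $v$, let $s_v$ be the corresponding composition. The balls $s_vB$ are pairwise disjoint.

Inside $\frac12B$, fix a model consisting of ten bands attached to the disc in five standard pairs, each pair having Seifert matrix $\begin{pmatrix}0&1\\0&0\end{pmatrix}$. For each vertex $v$ of the tree, attach the image of this model under $s_v$. The resulting surface has Seifert matrix $V_0$, and its $i$-th basis curve runs once over the $i$-th band. By Lemma 5.2 its boundary has distortion $\lesssim1$.

*Step 2: bringing bands together.* A *socket* is a ball in which the surface is similar to the following model. The model is the ball of radius $10$ about the origin, met by the two flat strips
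$$A_1=\{(-r,0,s):|r-1|\le0.1\},\qquad A_2=\{(1+r,s,0):|r-1|\le0.1\}.$$
Each strip is a piece of a band, running in the direction of $s$. We arrange seven sockets for every pair of bands $i,j$ at equal or adjacent vertices, allowing $i=j$.

To do this uniformly, first consider the root with all ten children present. For each pair consisting of a band at the root and a band at the root or at a child, choose seven *connectors*. A connector consists of a cross-cut of each of the two bands and an arc joining these cross-cuts that otherwise misses the surface. Choose all connectors in $\operatorname{int}U\setminus\bigcup_{k,l}s_ks_lU$.

Using distinct cross-cuts and general position, make this finite family pairwise disjoint and disjoint from its images under the $s_k$. The same then holds for thin neighbourhoods of the connectors. The images of these neighbourhoods under all the $s_v$ are therefore pairwise disjoint.

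In each of the finitely many neighbourhoods at the root, fix a compactly supported isotopy that narrows the two bands and drags them into a socket. Transport these isotopies by the $s_v$, and perform those whose two bands are present. Their supports are disjoint and they have finitely many similarity types. So the resulting diffeomorphism of $\mathbb R^3$ and its inverse have universally bounded derivatives. The Seifert matrix is still $V_0$, and the distortion is still $\lesssim1$.

*Step 3: coiling.* Fix a smooth function $\chi$ with $\chi(s)=0$ for $s\le-0.1$ and $\chi(s)=1$ for $s\ge0.1$. Given integers $a,b$, modify the model socket as follows.

- Rotate each point of $A_1$ about the axis $\{(0,0,s)\}$ through the angle $2\pi a\chi(s)$.
- Rotate each point of $A_2$ about the axis $\{(1,s,0)\}$ through the angle $2\pi b\chi(s)$.

The strips become spiral ramps. The first follows the unit circle $C_1$ about $(0,0,0)$ in the plane $x_3=0$. The second follows the unit circle $C_2$ about $(1,0,0)$ in the plane $x_2=0$. These circles form a Hopf link and are at distance $1$ from each other. The two modified strips stay at distance at least $\frac12$.

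On each strip the modification preserves the distance $r$ to the axis and the height $s$ along it. Hence it does not decrease distances within a strip. It multiplies lengths by $\lesssim1+|a|+|b|$. By Lemma 5.2, if we coil all sockets with parameters $|a|,|b|\le m$, the boundary has distortion $\lesssim m$.

It remains to compute the Seifert matrix. Recall that $a$ full twists along a disc $D$ change the linking number of cycles $k,k'$ by $\pm a(k\cdot D)(k'\cdot D)$ [R, Chapter 9]. Coiling $A_\nu$ amounts to twisting along the flat disc of radius $1.2$ concentric and coplanar with $C_\nu$, and twisting back along the one of radius $0.8$.

Let $k,k'$ be a cycle on the surface and the push-off of a cycle. Suppose they run algebraically $\lambda,\lambda'$ times along $A_1$ and $\mu,\mu'$ times along $A_2$. Coiling $A_1$ changes their linking number by $\pm a\lambda\lambda'$. Coiling $A_2$ afterwards changes it by
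$$\pm b\big[(\mu\pm a\lambda)(\mu'\pm a\lambda')-a^2\lambda\lambda'\big]=\pm b\mu\mu'\pm ab(\lambda\mu'+\mu\lambda').$$
So a socket for bands $i,j$ adds
$$\pm aE_{ii}\pm bE_{jj}\pm ab(E_{ij}+E_{ji})$$
to the Seifert matrix. Here $E_{ij}$ is a matrix unit, and the signs do not depend on $a,b$.

The contributions of different sockets add. Two further sockets, with parameters $(\pm a,0)$ and $(0,\pm b)$, cancel the linear terms. Every integer of absolute value at most $m^2$ has the form $a\cdot m+a'\cdot1$ with $|a|,|a'|\le m$. So six sockets realize any required off-diagonal entry or even diagonal entry of $\Sigma$. The seventh, with parameters $(\pm1,0)$, corrects the parity of a diagonal entry when needed. ∎

## 6. Proof of Theorem B

Fix $\Delta=F(X)$ and put
$$\rho=\rho(\Delta),\qquad R=\lceil16/\rho\rceil,\qquad S=8R.$$
By Proposition 5.1, it suffices to find a tree-like $V$ with $\Delta_V=\Delta$ and $|\Sigma_{ij}|\le2S$. The size of $V$ is unrestricted.

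### 6.1. Encoding polynomials by networks

A *network* is a finite directed graph with integer edge weights. The *walk sum* from $i$ to $j$ is the sum, over directed walks from $i$ to $j$, of $Y^{\text{length}}$ times the product of the weights. It equals the $(i,j)$ entry of $(I-YW)^{-1}$, where $W$ is the weighted adjacency matrix. Encoding polynomials in determinants this way is standard; compare [Val].

**Lemma 6.1.** *There is $k_0=k_0(S)$ with the following property. Let $p=\sum_{k\ge k_0}p_kY^k$ be an integer polynomial with $|p_k|\le S^k$. Then $p$ is the walk sum from a source to a sink in an acyclic network whose weights have absolute value at most $2S$.*

*Moreover, the vertices of this network map at most four-to-one to a rooted binary tree. Adjacent vertices go to equal or adjacent vertices, and the source and sink are exactly the vertices over the root.*

*Proof.* First consider a monomial $eY^l$ with $l\geq1$ and $|e|<(2S)^l$. Write $e=\sum_{i=0}^{l-1}d_i(2S)^{l-1-i}$ with $|d_i|<2S$. Take a path $a_0\to\dots\to a_{l-1}$ with weights $1$, a path $b_1\to\dots\to b_l$ with weights $2S$, and edges $a_i\to b_{i+1}$ with weights $d_i$. In this *ladder*, the walk sum from $a_0$ to $b_l$ is $eY^l$.

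By Kraft's inequality there is a rooted binary tree with one leaf at depth $h_k=\lceil2\log_2k\rceil+1$ for each $k$ with $p_k\ne0$. Take two copies with weights $1$, one directed away from its root and the other towards its root. These roots are the source and the sink. Join the two leaves labelled $k$ by the ladder for $p_kY^{k-2h_k}$. This ladder exists because $S^k<(2S)^{k-2h_k}$ for all $k\ge k_0(S)$.

For the last statement, identify the two copies of the tree and fold each ladder in half. That is, send $a_i$ and $b_i$ to position $\min(i,l-i)$ on a path hanging from the corresponding leaf. ∎

### 6.2. An approximate factorization

We use the following fact. Let $G\in1+Z\,\mathbb Z[[Z]]$ be holomorphic and zero-free in $|Z|<s\le1$. Then
$$G=\prod_{k\ge1}(1-Z^k)^{b_k},\qquad b_k\in\mathbb Z,\qquad\sum_k|b_k|\,|Z|^k<\infty\ \text{ for }|Z|<s. \tag{6.1}$$
Indeed, the formal product exists by induction on $k$. If $-ZG'/G=\sum a_nZ^n$, then $a_n=\sum_{k\mid n}kb_k$. Möbius inversion gives $|b_k|\le\max_{n\le k}|a_n|$, which proves convergence.

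**Lemma 6.2.** *There are $\kappa\in\{0,1\}$ and $\phi\in1+Y\mathbb Z[[Y]]$, holomorphic and zero-free in $|Y|<\rho/4$, such that near $t=1$,*
$$\Delta=(1+\kappa X)\,\phi(Y)\,\phi(\bar Y).$$

*Proof.* Write $F'(0)=\kappa-2j$ with $j\in\mathbb Z$. Applying (6.1) in $|X|<\rho^2/2$ gives
$$F=(1+\kappa X)(1-2X)^j\prod_{k\ge2}(1-X^k)^{b_k}.$$
We have $1-2X=(1-Y)(1-\bar Y)$. For $k\ge2$, put $u_k=\frac12\big(1-\sqrt{1+4X^{k-1}}\big)$. Its nonzero coefficients are Catalan numbers up to sign, and $|u_k|\le2|X|^{k-1}$ for $|X|<\frac14$. Also
$$(1+Yu_k)(1+\bar Yu_k)=1+X(u_k-u_k^2)=1-X^k.$$
If $|Y|<\rho/4$, then $|X|<\rho^2/12$. So $\phi=(1-Y)^j\prod_{k\ge2}(1+Yu_k)^{b_k}$ converges there and has the required properties. ∎

Apply (6.1) to $\phi$, and remove the negative exponents using $(1-Y^k)^{-1}=\prod_{i\ge0}(1+Y^{2^ik})$. This writes $\phi$ as a product of factors $1\pm Y^k$, absolutely convergent in $|Y|<\rho/4$. Splitting off sufficiently many factors gives
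$$\phi=f_1\cdots f_{n-1}\cdot\Big(1+\sum_{k\ge k_0}e_kY^k\Big),$$
where each $f_i$ has the form $1\pm Y^k$, and the last sum has modulus at most $1$ on $|Y|\le\rho/8$. The $e_k$ are integers, and $|e_k|\le S^k$ by Cauchy's estimate.

From now on $n$ is fixed and $N$ is a sufficiently large integer. Put
$$f_n=1+\sum_{k_0\le k<2N}e_kY^k,\qquad f=f_1\cdots f_n.$$

**Lemma 6.3.** *For large $N$ there are polynomials $g_1,h_1,g_2,h_2\in\mathbb Z[Y]$ that satisfy the hypotheses of Lemma 6.1 and the identity*
$$\Delta=(1+\kappa X)f\bar f+X(Y\bar Y)^n\sum_{\nu=1}^2\big(g_\nu\bar h_\nu+h_\nu\bar g_\nu\big). \tag{6.2}$$

*Proof.* The Laurent polynomial $\Delta-(1+\kappa X)f\bar f$ is symmetric and vanishes to order at least $2N$ at $t=1$. So it equals $X^NG(X)$ with $G\in\mathbb Z[X]$. For large $N$ we have $\deg G\le2N$.

The polynomials $f$ are bounded on $|Y|\le\rho/8$, uniformly in $N$. By (4.1), $X^NG$ is therefore bounded on $|X|<\rho^2/128$, uniformly in $N$. Since $128/\rho^2\le R^2/2$, Cauchy's estimate shows that for large $N$ the coefficient of $X^k$ in $G$ has modulus at most $R^{2N+2k}$.

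Put $L=N-n-2$. Dividing the coefficients with remainder, write $G=R^LG_1+G_2$. The coefficient of $X^k$ in either $G_\nu$ has modulus at most $R^{L+2n+4+2k}$. Define
$$h_1=R^LY^Lt^{2N},\qquad h_2=Y^Lt^{2N},\qquad g_\nu=(-1)^NY^{L+1}t^{2N}G_\nu(X).$$
These are integer polynomials in $Y$, because $t^{2N}X^k=Y^{2k}(1+Y)^{2N-k}$. Using $Y+\bar Y=X=-Y\bar Y$, we find
$$\sum_\nu(g_\nu\bar h_\nu+h_\nu\bar g_\nu)=(-1)^N(-X)^LXG.$$
This gives (6.2).

For large $N$ the four polynomials are divisible by $Y^{k_0}$. To bound their coefficients, use the submultiplicative norm $\|\sum p_kY^k\|=\sum|p_k|S^{-k}$. Since $\|t\|\le2$ and $S=8R$,
$$\|h_\nu\|\le4^N8^{-L},\qquad\|g_\nu\|\le2R^{2n+4}\,4^N8^{-L}.$$
Both bounds are less than $1$ for large $N$. ∎

### 6.3. The Seifert matrix

Build a network as follows.

1. Start with a path $o\to c_1\to\dots\to c_n$ with weights $1$.
2. For $i<n$, where $f_i=1\pm Y^k$, attach at $c_i$ a directed cycle of length $k$ with weights $\mp1,1,\dots,1$.
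3. Attach the network of Lemma 6.1 for $1-f_n$, identifying both its source and its sink with $c_n$.
4. Attach the networks for $g_1,h_1,g_2,h_2$, identifying their sources with $c_n$. Call their sinks $i_1,j_1,i_2,j_2$.

Let $W$ be the weighted adjacency matrix and $M=I-YW$. Let $v_i=(M^{-1})_{oi}$ be the walk sum from $o$ to $i$.

Every directed cycle passes through exactly one $c_i$, and the first-return walks at $c_i$ sum to $1-f_i$. Therefore
$$\det M=f,\qquad v_o=1,\qquad v_{i_\nu}=\frac{Y^ng_\nu}f,\qquad v_{j_\nu}=\frac{Y^nh_\nu}f.$$

Define
$$P=E_{oo},\qquad Q=\kappa E_{oo}+\sum_\nu(E_{i_\nu j_\nu}+E_{j_\nu i_\nu}),\qquad V=V_0+\begin{pmatrix}P&W^T\\W&Q\end{pmatrix}.$$
Divide the first block row of $tV-V^T$ by $t$, and interchange the block columns with one change of sign. Writing $M^*=\bar M^T$ and taking a Schur complement, we get
$$\Delta_V=\det\begin{pmatrix}M^*&\bar YP\\YQ&M\end{pmatrix}=f\bar f\,\det\big(I+XQ(M^*)^{-1}PM^{-1}\big).$$
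The matrix $(M^*)^{-1}PM^{-1}=\bar v\,v^T$ has rank one. Hence
$$\Delta_V=f\bar f\,\big(1+X\,v^TQ\,\bar v\big).$$
This is the right side of (6.2), so $\Delta_V=\Delta$.

All entries of $V-V_0$ have modulus at most $2S$. It remains to check that $V$ is tree-like; its index pairs are the vertices of the network. Start with the path $o,c_1,\dots,c_n$, rooted at $o$. Fold each cycle from step 2 in half onto a path hanging from $c_i$. Attach the five trees supplied by Lemma 6.1, identifying their roots with $c_n$.

The tree vertex $c_n$ has at most ten children and receives the five network vertices $c_n,i_1,j_1,i_2,j_2$. Every other tree vertex has at most two children and receives at most four. The nonzero entries of $W$, $P$ and $Q$ join equal or adjacent tree vertices. So $V$ is tree-like.

Proposition 5.1, with $m=\lceil\sqrt{2S}\,\rceil\lesssim\rho^{-1/2}$, now proves Theorem B. ∎
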